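\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\kk}{\Bbbk}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ho}{\operatorname{Hom}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\bg}{{\bar\gamma}}
\newcommand{\bd}{{\bar\delta}}

\title{Indecomposable modules of quaternion groups via tagged arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the indecomposable finite dimensional modules of the generalized quaternion $2$-groups over any field containing $\mathbb F_4$. The classification holds more generally for weighted surface algebras whose weighted valencies are at least four. Following Cho and Kim, we regard the tagging of an arc as an idempotent. Apart from band modules and explicit exceptional families, each indecomposable module is given by a periodic walk of arcs, together with an indecomposable automorphism or pair of idempotents.
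\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bondarenko and Drozd show in \cite{BD} that the non-cyclic $p$-groups which are tame in characteristic $p$ are the dihedral, semidihedral, and generalized quaternion $2$-groups. The indecomposable modules are listed in \cite{Bon}, \cite{Rin} for the first family and in \cite{CB3} for the second. Tameness of the third family is deduced from an embedding into a semidihedral group. This argument produces no list, and finding one is a long-standing problem (see \cite{Ben}, \cite{Erd} for background). To our knowledge, it has remained open even for the group of order eight.

The same gap appears for algebras of surfaces. When a punctured surface has nonempty boundary, a suitable triangulation has a skew-gentle Jacobian algebra \cite{GLS}, \cite{QZ}, and the tagged arcs of \cite{FST} appear in the classification of its modules. For closed surfaces, tameness is proved by degeneration \cite{GLS}, which again produces no list. Modulo the socle, these algebras and the quaternion group algebras belong to a single class \cite{Lad}, \cite{ES}.

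Cho and Kim \cite{CK} identify a tagging with the choice of an idempotent in the Fukaya category of a $\mathbb Z/2$-orbifold surface (see also \cite{AP}, \cite{BSW}). We take this as our starting point. Their idempotents come from averaging over an involution, which is impossible in characteristic two. We find instead that the defining relations of the algebra supply an idempotent at every corner of every triangle. It acts on the space of arc ends in that corner, and its image and kernel are the notched and plain ends.

The closest earlier work is \cite{CB3}, where Crawley-Boevey turns the one non-monomial relation of a semidihedral algebra into a special letter of a clan. Our use of an idempotent at a single corner is a version of his device. The new difficulty is that the long paths in different relations overlap, so the corners cannot be treated separately. We resolve this by adding two arcs for each edge of the triangulation, one at the bottom and one at the top of the flags of arc ends. We call the resulting objects \emph{tagged representations}.

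Let $\Lambda$ be one of the algebras in Definition \ref{def:alg}, and let $\Lambda_0$ be its string algebra quotient.

\begin{thm}\label{thm:1}
Over any field, the indecomposable $\Lambda$-modules outside the exceptional families of Section \ref{sec:exc} correspond bijectively, up to isomorphism, to the indecomposable regular tagged representations.
\end{thm}

The correspondence $R\mapsto M(R)$ is given by explicit formulas. Tagged representations are governed by a clannish algebra, so \cite{CB2} turns it into a list.

\begin{thm}\label{thm:2}
Suppose that $\kk\ne\mathbb F_2$. Every indecomposable $\Lambda$-module occurs exactly once in the following list.
\begin{enumerate}
\item The band modules of $\Lambda_0$.
\item The modules $M(R(w,V))$, where $w$ is an asymmetric regular walk and $V$ is an indecomposable $\kk[\xi^{\pm1}]$-module.
\item The modules $M(R(w,V))$, where $w$ is a symmetric regular walk and $V$ is an indecomposable module over $\kk\langle e,e'\rangle/(e^2-e,\,e'^2-e')$.
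\item The modules $Z(\delta,n)$ and $P(i,n;\tau,\sigma)$ of Lemma \ref{lem:exc}.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:3}
Let $G$ be the generalized quaternion $2$-group of order $4k\geq 8$ and let $\kk\supseteq\mathbb F_4$. The indecomposable $\kk G$-modules are $\kk G$ and the modules of Theorem \ref{thm:2} for the quiver with one vertex and two loops, with $f=\mathrm{id}$, $N=2k$, and $c=1$.
\end{thm}

Let us show in the simplest case how an idempotent solves a relation.

\begin{example}
For the group of order eight, the relations modulo the socle include $x^2=yxy$ and $y^2=xyx$. Let $V$ be a vector space with idempotents $e_x,e_y$. For $u\in\im e_x$, adjoin to $V$ a chain $\hat u,\ y\hat u,\ xy\hat u,\ yxy\hat u$ depending linearly on $u$, and put
\[
x\hat u=u,\qquad xv=yxy\,\widehat{e_xv}\quad(v\in V).
\]
Do the same with $x$ and $y$ exchanged. Then $x^2\hat u=yxy\hat u$ because $e_xu=u$. This is the family (3) for the shortest arc. When $\dim V=1$, the four taggings give modules of dimensions $1,5,5,9$.
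\end{example}

\section*{Organization}
Section 2 introduces the algebras. Section 3 defines and classifies tagged representations. In Section 4, we construct the modules. In Section 5, we extract a tagged representation from an arbitrary module, and in Section 6, we determine how much of the module it remembers. The three theorems are proved in Section 7.

\section*{Convention}
The field $\kk$ is arbitrary unless stated otherwise. All modules are finite dimensional. Paths are composed from right to left, as maps. Subspaces of modules are graded by the vertices.

\section{Algebras of triangulated surfaces}

\subsection{Triangulation quivers}
Let $Q$ be a finite quiver in which each vertex is the source of two arrows and the target of two arrows. Let $f$ be a permutation of the arrows with $s(f\gamma)=t\gamma$ and $f^3=\mathrm{id}$. We think of a vertex as an edge of a triangulation and of an arrow $\gamma$ as a \emph{corner}, with adjacent sides $s\gamma,t\gamma$ and opposite side $o\gamma=t(f\gamma)$.

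Write $\bg$ for the other arrow with the same source as $\gamma$, and $\gamma^*$ for the other arrow with the same target. Put $g\gamma=\overline{f\gamma}$. Then
\[
f\gamma^*=g\gamma,\qquad f^2\bg=g^{-1}\gamma ,
\]
where $f\gamma^*$ means $f(\gamma^*)$. Fix integers $N_\gamma\geq4$ and scalars $c_\gamma\neq0$, constant on $g$-orbits, with $g^{N_\gamma}\gamma=\gamma$. Writing $N=N_\gamma$, define paths
\[
\omega_{\gamma,j}=g^j\gamma\cdots g^2\gamma\cdot g\gamma,\qquad
\omega_\gamma=\omega_{\gamma,N-1},\qquad r_\gamma=\omega_{\gamma,N-2},\qquad
\zeta_\gamma=g^{N-2}\gamma\cdots g^2\gamma .
\]
The path $\zeta_\gamma$ has positive length and runs from $o\gamma^*$ to $o\bg$. We have
\begin{equation}\label{eq:paths}
r_\gamma=\zeta_\gamma\cdot f\gamma^*,\qquad r_{g\gamma}=f^2\bg\cdot\zeta_\gamma,\qquad
\omega_\gamma=f^2\bg\cdot\zeta_\gamma\cdot f\gamma^* .
\end{equation}
We call $f^2\gamma\cdot f\gamma$ a \emph{triangle path}.

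\begin{defn}\label{def:alg}
The algebra $\Lambda$ is the quotient of $\kk Q$ by the relations
\[
f^2\gamma\cdot f\gamma=c_\gamma\omega_\gamma,\qquad \alpha\,\omega_\gamma=\omega_\gamma\,\alpha=0
\qquad\text{for all arrows }\alpha,\gamma .
\]
Its quotient by all the $\omega_\gamma$ is denoted by $\Lambda_0$.
\end{defn}

This is the quotient by its socle of the weighted surface algebra with weighted valencies $N_\gamma$ and parameters $c_\gamma$ \cite{ES}. Over a self-injective algebra, the socle annihilates every non-projective indecomposable module. So only the projectives are lost in passing to $\Lambda$.

The opposite algebra has the same form, with $f,g$ inverted and with $\bg,\gamma^*$ exchanged. The word ``dually'' refers to this symmetry and vector space duality.

\subsection{Strings and their ends}
The algebra $\Lambda_0$ is a string algebra. Its indecomposable modules are the string and band modules, with no isomorphisms other than those from reversing or rotating words \cite{BR}. For a $\Lambda_0$-module $X$, consider the subquotient
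\[
H_\gamma(X)=\ker f^2\gamma\,/\im f\gamma
\]
of $X_{o\gamma}$. It vanishes on band modules. Each of the two ends of a string contributes one basis vector to one $H_\gamma$, and we say that this end lies in the corner $\gamma$.

For a vector space $U$, let $C_\gamma(U)$ be the string module of $\zeta_\gamma$ tensored with $U$. It consists of copies $[U]_j$ of $U$ at the vertices $t(g^j\gamma)$, for $1\le j\le N_\gamma-2$, with $g^{j+1}\gamma\,[u]_j=[u]_{j+1}$. We denote the last copy by $[U]_{-2}$. The first copy contributes to $H_{\gamma^*}$ and the last to $H_\bg$.

For a vertex $i$ with outgoing arrows $\delta,\bd$, we have the band
\[
\beta_i=(f\delta)^{-1}\,r_\bd\,(f\bd)^{-1}\,r_\delta .
\]

\begin{defn}
A $\Lambda_0$-module $X$ is \emph{taut} if no summand is a band module of some $\beta_i$, and
\begin{equation}\label{eq:taut}
\zeta_\gamma(\ker f^2\gamma^*)\subseteq\im f\bg\qquad\text{for all }\gamma .
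\end{equation}
\end{defn}

This notion is self-dual. Band modules satisfy \eqref{eq:taut}. A string satisfies it if and only if each occurrence of a $\zeta_\gamma$ has an extremity where the string continues and changes direction. In particular, $C_\gamma(\kk)$ is not taut. By \eqref{eq:paths}, a taut module satisfies
\begin{equation}\label{eq:taut2}
r_\gamma(\ker f\gamma)=0,\qquad \im r_\gamma\subseteq\im f\bg .
\end{equation}

\section{Tagged representations}

\subsection{Idempotents at corners}
\begin{defn}
A \emph{tagged representation} $R$ consists of a taut module $X$, vector spaces $V_i^-,V_i^+$ for each vertex $i$, and the following data for each corner $\gamma$.
\begin{itemize}
\item A complex $V^-_{s\gamma}\xrightarrow{\lambda_\gamma}E_\gamma\xrightarrow{\rho_\gamma}V^+_{t\gamma}$, with $\lambda_\gamma$ injective and $\rho_\gamma$ surjective.
\item An isomorphism $\ker\rho_\gamma/\im\lambda_\gamma\cong H_\gamma(X)$.
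\item An idempotent endomorphism $e_\gamma$ of $E_\gamma$. We write $U_\gamma=\im e_\gamma$.
\end{itemize}
\end{defn}

A subspace $W\subseteq V_i^-$ is \emph{stable} if $e_\gamma$ preserves $\lambda_\gamma W$ for both $\gamma$ with source $i$. A subspace $W\subseteq V_i^+$ is \emph{stable} if $e_\gamma$ preserves $\rho_\gamma^{-1}W$ for both $\gamma$ with target $i$. We call $R$ \emph{regular} if no $V_i^-$ has a nonzero stable subspace and no $V_i^+$ has a proper one. We call $R$ \emph{pure of type $i^\pm$} if $X$ and all the spaces $V$ other than $V_i^\pm$ vanish.

\begin{lemma}\label{lem:split}
Every tagged representation has the form $R^0\oplus\bigoplus_i(R_i^-\oplus R_i^+)$, where $R^0$ is regular and $R_i^\pm$ is pure of type $i^\pm$.
\end{lemma}
\begin{proof}
Let $W$ be the smallest stable subspace of $V_i^+$, and let $\gamma$ range over the two arrows with target $i$. Each $e_\gamma$ descends to $\bar V=V_i^+/W$. Choose sections $\sigma_\gamma:\bar V\to E_\gamma$ commuting with $e_\gamma$. They split off a pure summand provided that $\rho_\gamma\sigma_\gamma=\rho_{\gamma^*}\sigma_{\gamma^*}$.

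We may add to $\sigma_\gamma$ any $\theta:\bar V\to\rho_\gamma^{-1}W$ commuting with $e_\gamma$. So it suffices to show that the maps $\rho_\gamma\theta$ span $\ho(\bar V,W)$. If $\psi:W\to\bar V$ annihilates them under the trace pairing, then $\psi\rho_\gamma e_\gamma=(1-e_\gamma)\psi\rho_\gamma$ on $\rho_\gamma^{-1}W$. Hence $\ker\psi$ is stable, and $\psi=0$ by minimality. The pure summands of type $i^-$ split off dually, and what remains is regular.
\end{proof}

\subsection{Arcs and walks}
In this subsection, we assume $\kk\neq\mathbb F_2$ and fix $\kappa\in\kk\setminus\{0,1\}$. We encode $e_\gamma$ by the operator $1+(\kappa-1)e_\gamma$.

An \emph{arc} is a taut string, possibly of length zero, or one of the symbols $i^-,i^+$. The ends of $i^-$ lie in the two corners with source $i$, and those of $i^+$ in the two corners with target $i$. A \emph{walk} is a periodic sequence $(a_j)_{j\in\mathbb Z}$ of oriented arcs such that $a_j$ finishes in the corner where $a_{j+1}$ starts. We fix one representative of each walk up to shift and reversal. A walk is \emph{regular} unless all its arcs are one and the same symbol $i^-$ or $i^+$.

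A walk is \emph{symmetric} if it is a shift of its reverse. No oriented arc equals its reverse, so the centers of symmetry are junctions. In this case, let $a_1,\dots,a_m$ be the arcs between two consecutive centers, and let $V$ be a space with two idempotents. In the asymmetric case, let $a_1,\dots,a_m$ be a minimal period, closed up cyclically, and let $V$ be a space with an automorphism $\xi$.

We define $R(w,V)$ as follows. A string $a_j$ contributes its string module tensored with $V$ to $X$. A symbol $i^\pm$ contributes $V$ to $V_i^\pm$. Each end in the corner $\gamma$ contributes $V$ to $E_\gamma$. In the symmetric case, the two given idempotents act at the two outer ends. At every other junction, $1+(\kappa-1)e_\gamma$ acts on $V\oplus V$ by
\[
\begin{bmatrix}0&-\kappa\\1&1+\kappa\end{bmatrix},
\]
with the smaller end listed first. In the asymmetric case, one of these matrices is conjugated by $\operatorname{diag}(1,\xi)$.

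To compare the two ends at a junction, read the walk away from it in both directions. On entering an arc, record $-$, $0$, or $+$ according as it is a symbol $i^-$, a string, or a symbol $i^+$. At each basis vector of a string, record $-$ if the next arrow points to it, $0$ if the string stops, and $+$ if the next arrow points away. Then compare lexicographically, with $-<0<+$.

\begin{prop}\label{prop:walks}
The indecomposable regular tagged representations are, without repetition, the taut band modules and the $R(w,V)$ with $w$ regular and $V$ indecomposable.
\end{prop}
\begin{proof}
We use the theorem of Crawley-Boevey \cite{CB2} (see also \cite{BC}). Consider a clannish algebra whose special loops satisfy quadratic equations with distinct nonzero roots. Its indecomposable modules are, without repetition, those attached to a string or band, up to equivalence, and an indecomposable module over $\kk$, $\kk^2$, $\kk[\xi^{\pm1}]$, or the free product $\kk^2*\kk^2$. The four cases are asymmetric strings, symmetric strings, asymmetric bands, and symmetric bands.

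Put $Z_\gamma=\ker f^2\gamma$ and $F_\gamma=\ker\rho_\gamma$. A tagged representation gives exact sequences
\[
0\to Z_{f^{-1}\gamma}\to X_{t\gamma}\to Z_\gamma\to H_\gamma\to0,
\]
\[
0\to V^-_{s\gamma}\to F_\gamma\to H_\gamma\to0,\qquad
0\to F_\gamma\to E_\gamma\to V^+_{t\gamma}\to0 .
\]
Take these spaces as vertices and these maps as arrows, impose that consecutive maps in each sequence compose to zero, and add a special loop with roots $1,\kappa$ at each $E_\gamma$. This is a clannish algebra. Tagged representations are its modules for which the sequences are exact and $X$ is a taut $\Lambda_0$-module.

Both conditions pass to summands. Exactness fails at the free end of a string and holds for bands. Bands without special letters are bands of $X$. The others are the walks, and their modules are the $R(w,V)$. By Lemma \ref{lem:split}, regularity removes exactly the pure ones.
\end{proof}

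\section{Modules of tagged representations}

\subsection{Skeleta and their realizations}
Let $Y=C\oplus X$, where $C=\bigoplus_\gamma C_\gamma(U_\gamma)$ for some vector spaces $U_\gamma$, and $X$ is taut. Then
\begin{equation}\label{eq:H}
H_\gamma(Y)=U_\bg\oplus H_\gamma(X)\oplus U_{\gamma^*},
\end{equation}
with outer summands represented by $[U_\bg]_{-2}$ and $[U_{\gamma^*}]_1$. On $Y$, the path $\zeta_\gamma$ maps $\ker f^2\gamma^*$ into $\ker f^2\bg$ and $\im f\gamma^*$ into $\im f\bg$. The induced map $H_{\gamma^*}(Y)\to H_\bg(Y)$ sends the last summand $U_\gamma$ identically to the first summand $U_\gamma$ and kills the others. Hence the spaces $U_\gamma$ and the filtration $U_\bg\subseteq U_\bg\oplus H_\gamma(X)\subseteq H_\gamma(Y)$ do not depend on the decomposition of $Y$.

\begin{defn}
A \emph{skeleton} consists of such a module $Y$, vertex-graded spaces $T,S$, and maps
\[
T_{t\gamma}\xrightarrow{a_\gamma}H_\gamma(Y)\xrightarrow{b_\gamma}S_{s\gamma}
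\]
subject to the following conditions. Write $a_\gamma=(a_\gamma^-,a_\gamma^0,p_{\gamma^*})$ in \eqref{eq:H}, and let $q_\bg$ be the restriction of $b_\gamma$ to $U_\bg$.
\begin{itemize}
\item $b_\gamma a_\gamma=c_\gamma q_\gamma p_\gamma$ for all $\gamma$.
\item $p:T\to\bigoplus U_\gamma$ is injective and $q:\bigoplus U_\gamma\to S$ is surjective.
\end{itemize}
\end{defn}

Choose lifts $A_\gamma:T_{t\gamma}\to\ker f^2\gamma$ of $a_\gamma$, extensions $B_\gamma:Y_{o\gamma}/\im f\gamma\to S_{s\gamma}$ of $b_\gamma$, and arbitrary maps $\phi_\alpha:T_{s\alpha}\to S_{t\alpha}$. The \emph{realization} $M(A,B,\phi)$ is $T\oplus Y\oplus S$, where an arrow $\alpha$ acts by
\[
\begin{bmatrix}0&0&0\\A_{f^{-1}\alpha}&\alpha&0\\ \phi_\alpha&B_{f\alpha}&0\end{bmatrix}.
\]
The paths $f^2\gamma\cdot f\gamma$ and $\omega_\gamma$ kill $Y\oplus S$. By \eqref{eq:paths}, they act on $T$ as $b_\gamma a_\gamma$ and $b_\bg\zeta_\gamma a_{\gamma^*}=q_\gamma p_\gamma$. So every realization is a $\Lambda$-module.

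We call $A$ \emph{standard} if the $C$-component of each $A_\gamma$ lies in $[U_\bg]_{-2}\oplus[U_{\gamma^*}]_1$. We call $B$ \emph{standard} if each $B_\gamma$ vanishes on all the copies $[U_\delta]_j$ other than these two.

\subsection{The module $M(R)$}
Let $R$ be a tagged representation. Define $T_{t\gamma}$ as the pullback of $U_\gamma\to V^+_{t\gamma}\leftarrow U_{\gamma^*}$, and $S_{s\gamma}$ as the pushout of $U_\gamma\leftarrow V^-_{s\gamma}\to U_\bg$. Their structure maps $p,q$ satisfy
\begin{equation}\label{eq:squares}
\rho_\gamma p_\gamma=\rho_{\gamma^*}p_{\gamma^*},\qquad
q_\gamma e_\gamma\lambda_\gamma=q_\bg e_\bg\lambda_\bg .
\end{equation}
We call $R$ \emph{non-degenerate} if all these squares are bicartesian. This means that $\rho_\gamma U_\gamma+\rho_{\gamma^*}U_{\gamma^*}=V^+_{t\gamma}$ and $\ker e_\gamma\lambda_\gamma\cap\ker e_\bg\lambda_\bg=0$. Both left-hand sides are stable subspaces, so regular representations are non-degenerate.

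For non-degenerate $R$, choose splittings $E_\gamma=V^-_{s\gamma}\oplus H_\gamma(X)\oplus V^+_{t\gamma}$ and write $v=v^-+v^0+v^+$. We put
\begin{equation}\label{eq:ab}
\begin{aligned}
a_\gamma(z)&=\big(c_\gamma e_\bg\lambda_\bg(p_\gamma z)^-,\ (p_\gamma z)^0,\ p_{\gamma^*}z\big),\\
b_\gamma(u,h,u')&=q_\bg u+c_\gamma q_\gamma e_\gamma(h+\rho_{\gamma^*}u').
\end{aligned}
\end{equation}
By \eqref{eq:squares}, we have $b_\gamma a_\gamma=c_\gamma q_\gamma e_\gamma p_\gamma=c_\gamma q_\gamma p_\gamma$. Thus we obtain a skeleton $D(R)$.

\begin{defn}
For regular $R$, we set $M(R)=M(A,B,0)$, where $A,B$ are standard for $D(R)$.
\end{defn}

Propositions \ref{prop:skel} and \ref{prop:normal} will show that the choices do not affect its isomorphism class. The dual of $M(R)$ has the same form. It comes from the dual of $R$, with the identifications of the $H_\gamma$ rescaled, and this representation is again regular.

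\subsection{Exceptional modules}\label{sec:exc}
Fix a vertex $i$, and let $\delta$ range over its two outgoing arrows. A \emph{cyclic datum} consists of maps $h_\delta:L_\delta\to L_\bd$, injections $a'_\delta:T'\to L_\delta$, and surjections $b'_\delta:L_\delta\to S'$ such that
\begin{equation}\label{eq:cyc}
h_\delta a'_\delta=c_\bd a'_\bd,\qquad b'_\bd h_\delta=c_\delta b'_\delta,\qquad b'_\delta a'_\delta=0 .
\end{equation}
Its \emph{exceptional module} has $T'$ and $S'$ at the vertex $i$ and, for each $\delta$, a row of copies of $L_\delta$:
\[
T'\xrightarrow{\ \delta\ }L_\delta^{(1)}\xrightarrow{g\delta}L_\delta^{(2)}\to\cdots\to L_\delta^{(N_\delta-1)}\xrightarrow{g^{-1}\delta}S' .
\]
The first and last arrows act by $a'_\delta$ and $b'_\delta$, and the others by the identity. In addition, $f\delta$ maps $L_\delta^{(1)}$ to the last copy of $L_\bd$ by $h_\delta$. For a representation of this shape, the relations of $\Lambda$ are exactly \eqref{eq:cyc}.

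\begin{lemma}\label{lem:exc}
Put $\mu=h_\bd h_\delta$ and $c=c_\delta c_\bd$. The indecomposable cyclic data are the following.
\begin{enumerate}
\item $T'=S'=0$, both $h$ are invertible, and $\mu$ is indecomposable. These give the band modules of $\beta_i$.
\item $T'=S'=0$, and $h$ is a single nilpotent chain of total dimension $n\geq1$ which finishes in $L_\delta$. This gives a string module $Z(\delta,n)$.
\item Both $h$ are invertible and $\mu$ is a Jordan block of size $n\ge1$ with eigenvalue $c$. The space $T'\subseteq\ker(\mu-c)$ has dimension $\tau\in\{0,1\}$, and the quotient $S'$ of $\operatorname{coker}(\mu-c)$ has dimension $\sigma\in\{0,1\}$. Here $(\tau,\sigma)\ne(0,0)$ and $(n,\tau,\sigma)\neq(1,1,1)$. We denote the module by $P(i,n;\tau,\sigma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:cyc}, we have $(\mu-c)a'_\delta=0$ and $b'_\delta(\mu-c)=0$. So the Fitting summand on which $\mu-c$ is invertible splits off with $T'=S'=0$. It is a representation of an oriented $2$-cycle, hence a sum of data of types (1) and (2).

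On the other summand, identify $L_\bd$ with $L_\delta$ by $h_\delta$. What remains is $T'\xrightarrow{a'}L_\delta\xrightarrow{b'}S'$ with a nilpotent loop $\nu=\mu-c$ and relations $\nu a'=b'\nu=b'a'=0$. This is a module over a string algebra without bands. Its strings meeting $L_\delta$ are $\nu^{n-1}$ with $a'$ optionally attached at the bottom and $b'$ at the top, where both may be attached only if $n>1$.
\end{proof}

\section{From modules to tagged representations}

\subsection{Frames}
Let $M$ be a $\Lambda$-module. Consider submodules $S\subseteq K$ such that $S$ and $T=M/K$ are semisimple, $\omega_\gamma M\subseteq S$, and $\omega_\gamma K=0$ for all $\gamma$. Suppose that $K/S=C\oplus X$, where $C=\bigoplus C_\gamma(U_\gamma)$ and $X$ is any $\Lambda_0$-module. Let $p_\gamma z$ be the $[U_\gamma]_1$-component of $g\gamma\cdot z$, and put $q_\gamma u=g^{-1}\gamma\,[u]_{-2}\in S$. Neither depends on the lifts to $M$. We call these data a \emph{frame} if $p:T\to\bigoplus U_\gamma$ is injective and $q$ is surjective.

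\begin{prop}\label{prop:frame}
Every $\Lambda$-module is a realization of a skeleton.
\end{prop}
\begin{proof}
It suffices to find a frame with $X$ taut. Indeed, $f\gamma$ and $f^2\gamma$ then induce the maps $a_\gamma$ and $b_\gamma$ of a skeleton, and a linear splitting of $S\subseteq K\subseteq M$ exhibits $M$ as a realization.

\textbf{Step 1.} We construct a frame. Put $U_\gamma=\omega_\gamma M$, $S=\sum U_\gamma$, and $K=\bigcap\ker\omega_\gamma$. Choose a linear section $u\mapsto\hat u$ of $\omega_\gamma:M_{t\gamma}\to U_\gamma$ and a retraction $\nu_\gamma:M_{s\gamma}\to U_\gamma$. Write $\omega_\gamma=\omega'_{\gamma,j}\omega_{\gamma,j}$, and define
\[
\iota:C\to K/S,\quad [u]_j\mapsto\omega_{\gamma,j}\hat u,\qquad\quad
\pi:K/S\to C,\quad y\mapsto\sum_{\gamma,j}[\nu_\gamma\omega'_{\gamma,j}y]_j .
\]
These are homomorphisms, because triangle paths and the $\omega_\gamma$ map into $S$ and kill $K$.

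For $u\in U_\gamma$, the $[U_\delta]_1$-component of $\pi\iota[u]_1$ is $\nu_\delta\,r_{g\delta}\cdot g\gamma\,\hat u$. This is $u$ if $\delta=\gamma$. Otherwise it is zero, as the path is not composable or properly contains a triangle path. Thus $\pi\iota$ is the identity on the top of $C$, and $K/S=\iota C\oplus\ker\pi$. We get $p_\gamma=\omega_\gamma$, and $q_\gamma$ is the inclusion. So this is a frame.

\textbf{Step 2.} Take a frame with $\dim X$ minimal, and decompose $X$ into strings and bands. No summand is $C_\gamma(\kk)$, since it could be moved into $C$. Note also that $r_\gamma K\subseteq\soc M$, because $\omega$-paths and triangle paths kill $K$.

Suppose that a string violates \eqref{eq:taut} at an occurrence of $\zeta_\gamma$. At each extremity, it stops or continues in the same direction. It cannot continue at both, as $\omega_\gamma=0$ on $X$, and it cannot stop at both. By duality, we may assume that it stops at the initial vector $v$ and that $r_{g\gamma}v\neq0$. Lift $v$ to $\tilde v\in K$ and add $r_{g\gamma}\tilde v$ to $S$. The string now splits off a copy of $C_\gamma(\kk)$, which we move into $C$. The new vector of $S$ lies in the image of $q_\gamma$, and the old components of $p$ and $q$ are unchanged. This is a frame with smaller $X$, a contradiction.

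Finally, suppose that a summand is a band module of $\beta_i$. Add to $S$ the vectors $r_\delta\tilde v$, where $s\delta=i$ and $v$ runs over a basis of $L_\delta^{(1)}$. The summand becomes a sum of modules $C_{g^{-1}\delta}(\kk)$, and we reach the same contradiction.
\end{proof}

\subsection{Recovering the idempotents}
Fix a vector space $H$ and linear maps $p:P\to P'$, $q:O'\to O$, and $c:P\to O$. A \emph{factorization} is a complex $O'\hookrightarrow E\twoheadrightarrow P'$ with homology identified with $H$, together with a lift $a:P\to E$ of $p$ and an extension $b:E\to O$ of $q$ such that $ba=c$.

\begin{lemma}\label{lem:fact}
Let $(h,h')$ be a bicartesian square from $p_1:P_1\to P_1'$ to $p$. Pullback along $h'$ gives a bijection from the isomorphism classes of factorizations of $(p,q,c)$ to those of $(p_1,q,ch)$. The dual statement holds for $q$.
\end{lemma}
\begin{proof}
First suppose that $P_1=\ker p$, that $P_1'$ is a complement of $\im p$, and that $h,h'$ are the inclusions. Write $P=P_1\oplus J$. Then $E=E_1\oplus a(J)$, where $E_1$ is the pullback, and $c$ prescribes $b$ on $a(J)\cong J$. So every $E_1$ comes from a unique $E$.

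In general, choose such a special square $p_0\to p_1$. The composite $p_0\to p$ is also special, since $(h,h')$ is bijective on kernels and cokernels. As pullbacks compose, the claim follows.
\end{proof}

\begin{prop}\label{prop:skel}
The assignment $R\mapsto D(R)$ is a bijection from isomorphism classes of non-degenerate tagged representations to isomorphism classes of skeleta. It preserves direct sums.
\end{prop}
\begin{proof}
We first determine how $\operatorname{Aut}(Y)$ acts on \eqref{eq:H}. It preserves the filtration. Since $C$ and $X$ have no common summand, the $X$-block of an automorphism is invertible, and this block gives the action on $H_\gamma(X)$.

Moreover, every family of automorphisms of the $H_\gamma(Y)$ which preserves the filtrations and is trivial on their graded pieces is induced by an automorphism of $Y$. Indeed, by \eqref{eq:taut2}, any map $[U_{\gamma^*}]_1\to\ker f^2\gamma\subseteq X$ extends to a homomorphism $C_{\gamma^*}(U_{\gamma^*})\to X$. By \eqref{eq:taut}, it sends the classes of the last copy to zero. This realizes each elementary map $U_{\gamma^*}\to H_\gamma(X)$ with no other effect. The maps $H_\gamma(X)\to U_\bg$ are dual. The maps $U_{\gamma^*}\to U_\bg$ come from homomorphisms from the top of $C$ to its socle.

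So a skeleton amounts to $(X,U,T,S,p,q)$ together with a class of factorizations of $(p_{\gamma^*},q_\bg,c_\gamma q_\gamma p_\gamma)$ with $H=H_\gamma(X)$ for each $\gamma$, all up to isomorphism. Giving $(T,p)$ and $(S,q)$ is equivalent to giving the bicartesian squares \eqref{eq:squares}. Given these, a non-degenerate $R$ amounts to a factorization of $(\rho_\gamma|_{U_\gamma},e_\gamma\lambda_\gamma,\mathrm{id}_{U_\gamma})$ for each $\gamma$, since a factorization of the identity is an idempotent.

Now apply Lemma \ref{lem:fact} to the squares $(p_\gamma,\rho_{\gamma^*})$ and $(c_\gamma e_\bg\lambda_\bg,c_\gamma q_\gamma)$. The resulting bijection is given by \eqref{eq:ab}.
\end{proof}

\section{Normal forms}

In this section, we show that a skeleton determines its realization up to exceptional summands.

\subsection{Changes of basis}
\begin{lemma}\label{lem:AB}
Fix standard $A,B$ for a skeleton. Every realization is isomorphic to some $M(A,B,\phi)$.
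\end{lemma}
\begin{proof}
Changing the splitting by $\theta:T\to Y$ adds $f\gamma\cdot\theta$ to each lift of $a_\gamma$, and otherwise alters only $\phi$. Up to such changes, the lifts of $a$ form a torsor under $\bigoplus_i\ho(T_i,\Pi_i(Y))$, where
\[
\Pi_i(Y)=(\im\alpha\oplus\im\bar\alpha)/\{(\alpha y,\bar\alpha y):y\in Y_i\},\qquad s\alpha=i .
\]
For a string or band module, $\Pi$ has a basis of \emph{peaks}, the basis vectors on which two arrows act nontrivially. So $\Pi(C)=0$, and every class has a standard representative. We show that automorphisms of the skeleton move it to any other class while fixing the class of the extension of $b$. The dual argument then finishes the proof.

For $x\in X_{t\delta}$, let $\langle x\rangle_\delta\in\Pi_{t\delta}(X)$ be the class of $g\delta\cdot x\in\im g\delta$. This map is onto, with kernel $\ker f\delta+\ker g\delta$. By \eqref{eq:taut2}, there is a map $n_\delta:\Pi_{t\delta}(X)\to\Pi_{t\bd}(X)$ sending $\langle x\rangle_\delta$ to the class of $r_\delta x\in\im f\bd$.

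Up to sign, $n_\delta$ moves a peak along the subword $(f\bd)^{-1}r_\delta$. The arm $f\bd$ of the new peak has length one, while every $r_\gamma$ has length at least two. So only $n_\bd$ can act next. Since $X$ has no band $\beta_i$, all long products of the $n_\delta$ vanish. Let $\Pi^m$ be the sum of the images of the $m$-fold products.

Given maps $\theta_\delta:U_\delta\to X_{t\delta}$, define a homomorphism $\eta:C\to X$ by $[u]_j\mapsto\omega_{\delta,j}\theta_\delta u$. It vanishes on every $H_\gamma$ by \eqref{eq:taut2}, so $1+\eta$ is an automorphism of the skeleton. It changes the extension of $b$ only on $C$, and hence fixes its class by the dual of $\Pi(C)=0$. It changes the class of a standard lift of $a$ by
\[
\sum_\delta\big(\langle\theta_\delta\rangle_\delta\,p_\delta+n_\delta\langle\theta_\delta\rangle_\delta\,a_\bd^-\big).
\]
Since $p$ is injective, the first terms realize any map $T\to\Pi^m$, with the second terms taking values in $\Pi^{m+1}$. By descending induction on $m$, every map $T\to\Pi(X)$ is obtained.
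\end{proof}

For the rest of this section, given an arrow $\delta$, we write
\[
\gamma=f^{-1}\delta,\qquad \epsilon=g^{-1}\delta=\gamma^*=f^{-1}\bd .
\]
Thus $\phi_{f\delta}$ maps $T_{t\delta}$ to $S_{s\gamma}$.

\begin{lemma}\label{lem:phi}
Let $A,B$ be standard. The isomorphism class of $M(A,B,\phi)$ is unchanged by adding any of the following to $\phi$. Components not mentioned are zero.
\begin{enumerate}
\item[(a)] $\phi_{f\delta}=q_\bg\theta$ with $\theta:T_{t\delta}\to U_\bg$, or $\phi_{f\delta}=\theta p_{\delta^*}$ with $\theta:U_{\delta^*}\to S_{s\gamma}$.
\item[(b)] $\phi_{f\delta}=b_\gamma\theta p_\delta$ with $\theta:U_\delta\to H_\gamma(X)$, or $\phi_{f\delta}=q_\gamma\theta a_\delta^0$ with $\theta:H_\delta(X)\to U_\gamma$.
\item[(c)] $\phi_{f\delta}=b_\gamma\theta p_\delta$ and $\phi_{f\bd}=-q_\epsilon\theta a_\bd^-$, with $\theta:U_\delta\to U_\epsilon$ mapping to the last summand of $H_\gamma(Y)$.
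\end{enumerate}
\end{lemma}
\begin{proof}
Put $K=Y\oplus S$. Suppose that a nilpotent graded linear map $\Theta:M\to K$ kills $S$, and that each $[\alpha,\Theta]=\alpha\Theta-\Theta\alpha$ kills $K$ and has image in $S$. Then conjugation by $1+\Theta$ adds $[\alpha,\Theta]$ to $\phi_\alpha$. The second families in (a) and (b) are dual to the first ones. For the first family in (a), take $\Theta z=[\theta z]_{-2}$ for $z\in T_{t\delta}$, and zero elsewhere.

For (b) and (c), lift $\theta$ to $\tilde\theta:U_\delta\to\ker f^2\gamma\subseteq Y$. Put
\[
\Theta z=\tilde\theta p_\delta z\quad(z\in T_{t\delta}),\qquad
\Theta[u]_j=\omega_{\delta,j}\tilde\theta u\quad(u\in U_\delta),
\]
and zero elsewhere, with the paths evaluated in $K$. Since $\omega_\delta$ and the triangle paths kill $K$, the restriction of $\Theta$ is a homomorphism $K\to\operatorname{rad}K$. In particular, $\Theta$ is nilpotent.

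On $T$, the term $g\delta\cdot\Theta z$ cancels $\Theta[p_\delta z]_1$. Two terms remain. The arrow $f\delta$ contributes $b_\gamma\theta p_\delta$. The arrow $f\bd$ contributes
\[
-\Theta[a^-_\bd z]_{-2}=-r_\delta\tilde\theta a^-_\bd z=-b_{\bar\epsilon}\zeta_\epsilon\theta a^-_\bd z .
\]
This is zero in (b) and $-q_\epsilon\theta a_\bd^-z$ in (c).
\end{proof}

\subsection{Splitting off the exceptional part}
\begin{prop}\label{prop:normal}
Let $R$ be non-degenerate and decomposed as in Lemma \ref{lem:split}. Every realization of $D(R)$ is a direct sum of $M(R^0)$ and exceptional modules. The latter are absent if $R$ is regular.
\end{prop}
\begin{proof}
Choose the splittings and standard $A,B$ compatibly with the decomposition. By Lemma \ref{lem:AB}, only $\phi$ has to be considered. Let $\Phi_0$ be the span of the families in Lemma \ref{lem:phi}. Let $\Phi_1$ consist of the families
\[
\phi_{f\delta}=q_\gamma\theta_\delta p_\delta,\qquad \theta_\delta:U_\delta(R_i^-)\to U_\gamma(R_i^+),\quad i=s\delta .
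\]
We claim that every $\phi$ lies in $\Phi_0+\Phi_1$. Let the maps $\psi_\delta:S_{s\gamma}\to T_{t\delta}$ annihilate this sum under the pairing $\sum_\delta\operatorname{tr}(\psi_\delta\phi_{f\delta})$.

By (a), we have $\psi_\delta q_\bg=0$ and $p_{\delta^*}\psi_\delta=0$. Hence $\psi_\delta$ is determined by $p_\delta\psi_\delta q_\gamma e_\gamma:E_\gamma\to E_\delta$. By \eqref{eq:squares}, this map kills $\im\lambda_\gamma$ and lands in $\ker\rho_\delta$. By (b), it also kills $H_\gamma(X)$ and has no component in $H_\delta(X)$. Therefore
\[
p_\delta\psi_\delta q_\gamma e_\gamma=\lambda_\delta\chi_\delta\rho_\gamma
\]
for some $\chi_\delta:V_i^+\to V_i^-$. We obtain
\begin{equation}\label{eq:chi}
e_\delta\lambda_\delta\chi_\delta=\lambda_\delta\chi_\delta,\qquad
\chi_\bd\rho_\epsilon e_\epsilon=\chi_\bd\rho_\epsilon,\qquad
\lambda_\delta\chi_\delta\rho_\epsilon e_\epsilon=e_\delta\lambda_\delta\chi_\bd\rho_\epsilon .
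\end{equation}
The first two identities hold by construction. For the third, (c) gives $p_\delta\psi_\delta b_\gamma=a_\bd^-\psi_\bd q_\epsilon$ on $U_\epsilon$. Substitute \eqref{eq:ab} and cancel $c_\gamma=c_\bd$.

By \eqref{eq:chi} and its counterpart for $\bd$, both $\im\chi_\delta+\im\chi_\bd$ and $\ker\chi_\delta\cap\ker\chi_\bd$ are stable. As $R^0$ is regular, the former projects to zero in $V_i^-(R^0)$, and the latter contains $V_i^+(R^0)$. So the only possible block of $p_\delta\psi_\delta q_\gamma$ is $U_\gamma(R_i^+)\to U_\delta(R_i^-)$. This block vanishes because $\psi$ annihilates $\Phi_1$. The claim follows.

We may now assume $\phi\in\Phi_1$. Then $M(R^0)$ splits off, and the rest is a sum over $i$ of realizations of $D(R_i^-\oplus R_i^+)$. Each has the shape of an exceptional module, with
\[
L_\delta=U_\delta(R_i^-)\oplus U_\epsilon(R_i^+),\qquad T'=T(R_i^+),\qquad S'=S(R_i^-).
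\]
Indeed, $T(R_i^-)=U_\delta\oplus U_\bd$ extends the chains of $R_i^-$ by one copy at the top, and $S(R_i^+)=U_\epsilon\oplus U_{\epsilon^*}$ extends those of $R_i^+$ by one copy at the bottom. The maps $a^-_\delta$, $b_\gamma|_{U_\epsilon}$, and $\theta_\delta$ are the blocks of $h_\delta$.
\end{proof}

\section{Proof of the classification}

\subsection{Canonical submodules}
Call a subspace $S^\circ\subseteq M$ \emph{closed} if $f\gamma\cdot m\in S^\circ$ implies $r_\gamma m\in S^\circ$, for all $\gamma$ and $m\in M_{t\gamma}$. Let $\mathsf S(M)$ be the smallest closed subspace. Let $\mathsf K(M)$ be the annihilator of $\mathsf S$ of the dual module. Both constructions commute with isomorphisms and direct sums.

\begin{lemma}\label{lem:can}
For regular $R$, we have $\mathsf S(M(R))=S$ and $\mathsf K(M(R))=Y\oplus S$.
\end{lemma}
\begin{proof}
By duality, it suffices to prove the first equality.

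We show that $S$ is closed. Suppose that $f\gamma\cdot m\in S$, and let $z$ be the $T$-component of $m$. Then $a_\gamma z=0$. By \eqref{eq:ab}, we get $p_{\gamma^*}z=0$ and $p_\gamma z=\lambda_\gamma v$, where $e_\gamma\lambda_\gamma v=\lambda_\gamma v$ and $e_\bg\lambda_\bg v=0$. So $\kk v$ is stable, which forces $v=0$ and $z=0$. Since $r_\gamma$ kills $\ker f\gamma$ in $Y$, we conclude that $r_\gamma m\in S$.

Now let $S^\circ\subseteq S$ be closed. Put $U^\circ_\gamma=q_\gamma^{-1}S^\circ$ and $W_\gamma=\rho_\gamma(e_\gamma^{-1}U_\gamma^\circ)$. Suppose that $u\in U_{\gamma^*}$ and $\rho_{\gamma^*}u=\rho_\gamma v$ with $e_\gamma v\in U_\gamma^\circ$. Let $m\in Y$ represent $(c_\gamma e_\bg\lambda_\bg v^-,v^0,u)\in H_\gamma(Y)$. Then $f^2\gamma\cdot m=c_\gamma q_\gamma e_\gamma v\in S^\circ$, so $r_{f\gamma}m=q_{\gamma^*}u\in S^\circ$. This proves
\[
U_{\gamma^*}\cap\rho_{\gamma^*}^{-1}W_\gamma\subseteq U^\circ_{\gamma^*},
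\qquad\text{hence}\qquad
\dim U_{\gamma^*}/U^\circ_{\gamma^*}\le\dim V^+_{t\gamma}/W_\gamma\le\dim U_\gamma/U_\gamma^\circ .
\]
Exchanging $\gamma$ and $\gamma^*$ forces equality throughout. Thus
\[
U_\gamma^\circ=U_\gamma\cap\rho_\gamma^{-1}W_{\gamma^*},\qquad e_\gamma^{-1}U^\circ_\gamma=\rho_\gamma^{-1}W_\gamma .
\]
It follows that $W_\gamma\cap W_{\gamma^*}$ is stable, so it equals $V^+_{t\gamma}$. Therefore $U^\circ_\gamma=U_\gamma$ and $S^\circ=S$.
\end{proof}

\begin{lemma}\label{lem:distinct}
The modules of Lemma \ref{lem:exc}, for all vertices $i$, are indecomposable and pairwise non-isomorphic. None is isomorphic to $M(R)$ with $R$ regular.
\end{lemma}
\begin{proof}
First let both maps $h$ be invertible. Modulo $S'$, an arrow acts on each of $T'$ and $L_\delta^{(j)}$ either injectively or by zero, and the nonzero images lie in different summands. A path $r_\gamma$ is nonzero modulo $S'$ only on $T'$ or on some $L_\delta^{(1)}$, and there $f\gamma$ is injective. So $S'$ is closed. Conversely, $S'=r_{g\delta}L_\delta^{(2)}$ and $f(g\delta)$ kills $L_\delta^{(2)}$. Hence $\mathsf S=S'$, and dually $M/\mathsf K=T'$.

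Thus $\mathsf K/\mathsf S$ is the band module of $\beta_i$ defined by $h$. Together with $\dim\mathsf S$ and $\dim M/\mathsf K$, it determines the datum. It also distinguishes $M$ from every $M(R)$, by Lemma \ref{lem:can}. In a decomposition of $M$ into two summands, one has $\mathsf K=\mathsf S$ and so has dimension at most two. All $r_\gamma$ vanish on it, so its $\mathsf S$ is zero and its $\mathsf K$ is everything. Hence that summand is zero.

The $Z(\delta,n)$ are string modules of distinct strings. They differ from the band modules, and also from the $P(i,n;\tau,\sigma)$, on which some $\omega_\gamma$ is nonzero. As $h$ is nilpotent, induction shows that $\mathsf S$ contains the last copies of $L_\delta$ and $L_\bd$. Dually, $\mathsf K$ lies in the sum of the copies with $j\geq2$. If $Z(\delta,n)$ were some $M(R)$, every $\zeta_\gamma$ would therefore vanish on $Y=\mathsf K/\mathsf S$. Then all $U_\gamma$ would vanish, and so would $S=\mathsf S$, a contradiction.
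\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{thm:1}]
By Propositions \ref{prop:frame}, \ref{prop:skel}, and \ref{prop:normal}, every module is a direct sum of modules from Lemma \ref{lem:exc} and modules $M(R)$ with $R$ regular and indecomposable.

By Lemma \ref{lem:can}, the skeleton $D(R)$ is recovered from $M(R)$, compatibly with isomorphisms and direct sums. By Proposition \ref{prop:skel}, $M(R)$ therefore determines $R$, and a nontrivial decomposition of $M(R)$ gives one of $R$. Lemma \ref{lem:distinct} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Combine Theorem \ref{thm:1} with Proposition \ref{prop:walks}. A taut band module $X$ has $M(X)=X$, and the remaining band modules are those of Lemma \ref{lem:exc}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
By Dade \cite{Dad} (see also \cite{CT}, \cite{Erd}), the radical of $\kk G$ has generators $x,y$ such that $(xy)^k=(yx)^k$ spans the socle, $x^2y=yx^2=xy^2=y^2x=0$, and
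\[
x^2\equiv(yx)^{k-1}y,\qquad y^2\equiv(xy)^{k-1}x\pmod{\soc\kk G}.
\]
For the quiver with loops $x,y$ and $f=\mathrm{id}$, the right-hand sides are $\omega_x$ and $\omega_y$. So $\kk G/\soc\kk G$ is a quotient of $\Lambda$. The latter is spanned by the $4k-1$ alternating words of length less than $2k$, so the two algebras are isomorphic. Since $\kk G$ is local and self-injective, its only indecomposable module not annihilated by the socle is $\kk G$ itself.
\end{proof}

\begin{thebibliography}{BSW}
\bibitem[AP]{AP} C. Amiot and P.-G. Plamondon, \emph{Skew-group $A_\infty$-categories as Fukaya categories of orbifolds}, arXiv:2405.15466.
\bibitem[BSW]{BSW} S. Barmeier, S. Schroll, and Z. Wang, \emph{Partially wrapped Fukaya categories of orbifold surfaces}, arXiv:2407.16358.
\bibitem[BC]{BC} R. Bennett-Tennenhaus and W. Crawley-Boevey, \emph{Semilinear clannish algebras}, Proc. Lond. Math. Soc. 129 (2024).
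\bibitem[Ben]{Ben} D. J. Benson, \emph{Representations and cohomology I}, Cambridge University Press, 1991.
\bibitem[Bon]{Bon} V. M. Bondarenko, \emph{Representations of dihedral groups over a field of characteristic 2}, Mat. Sb. 96 (1975).
\bibitem[BD]{BD} V. M. Bondarenko and Yu. A. Drozd, \emph{The representation type of finite groups}, Zap. Nauchn. Sem. LOMI 71 (1977).
\bibitem[BR]{BR} M. C. R. Butler and C. M. Ringel, \emph{Auslander--Reiten sequences with few middle terms and applications to string algebras}, Comm. Algebra 15 (1987).
\bibitem[CT]{CT} J. F. Carlson and J. Th\'evenaz, \emph{Torsion endo-trivial modules}, Algebr. Represent. Theory 3 (2000).
\bibitem[CK]{CK} C.-H. Cho and K. Kim, \emph{Topological Fukaya category of tagged arcs}, arXiv:2404.10294.
\bibitem[CB2]{CB2} W. Crawley-Boevey, \emph{Functorial filtrations II: clans and the Gelfand problem}, J. London Math. Soc. 40 (1989), 9--30.
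\bibitem[CB3]{CB3} W. Crawley-Boevey, \emph{Functorial filtrations III: semidihedral algebras}, J. London Math. Soc. 40 (1989), 31--39.
\bibitem[Dad]{Dad} E. C. Dade, \emph{Une extension de la th\'eorie de Hall et Higman}, J. Algebra 20 (1972).
\bibitem[Erd]{Erd} K. Erdmann, \emph{Blocks of tame representation type and related algebras}, Lecture Notes in Math. 1428, Springer, 1990.
\bibitem[ES]{ES} K. Erdmann and A. Skowro\'nski, \emph{Weighted surface algebras}, J. Algebra 505 (2018).
\bibitem[FST]{FST} S. Fomin, M. Shapiro, and D. Thurston, \emph{Cluster algebras and triangulated surfaces I}, Acta Math. 201 (2008).
\bibitem[GLS]{GLS} C. Gei\ss, D. Labardini-Fragoso, and J. Schr\"oer, \emph{The representation type of Jacobian algebras}, Adv. Math. 290 (2016).
\bibitem[Lad]{Lad} S. Ladkani, \emph{From groups to clusters}, in: Representation theory, current trends and perspectives, EMS, 2017.
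\bibitem[QZ]{QZ} Y. Qiu and Y. Zhou, \emph{Cluster categories for marked surfaces: punctured case}, Compos. Math. 153 (2017).
\bibitem[Rin]{Rin} C. M. Ringel, \emph{The indecomposable representations of the dihedral 2-groups}, Math. Ann. 214 (1975).
\end{thebibliography}

\end{document}
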